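\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\def\theenumi{\roman{enumi}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\curve}{\mathcal C}
\newcommand{\vE}{\mathcal E}
\newcommand{\vA}{\mathcal A}
\newcommand{\vX}{\mathcal X}
\newcommand{\OO}{\mathcal O}
\newcommand{\fg}{\mathfrak g}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\meas}{\operatorname{meas}}

\title[Nodal intersections on the torus]{The sharp lower bound for nodal intersections on the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

\subsection{Nodal intersections}
Let $\TT^2=\R^2/\Gamma$ be a flat torus, and let $F\not\equiv0$ be a real-valued solution of $-\Delta F=\lambda^2F$ on $\TT^2$. For a curve $\curve\subset\TT^2$ (always compact, connected and embedded), write
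\[
N_{F,\curve}=\#\{x\in\curve:F(x)=0\}.
\]
Since $F$ oscillates on the scale $1/\lambda$, one expects $N_{F,\curve}$ to have order $\lambda$.

Suppose for the moment that the torus is $\R^2/2\pi\Z^2$, that $\curve$ is smooth with nowhere vanishing curvature, and that $\lambda$ is large. For real analytic $\curve$, Bourgain and Rudnick \cite{BR12} showed that $\lambda^{1-o(1)}\ll N_{F,\curve}\ll\lambda$. They conjectured that
\begin{equation}\label{conj}
N_{F,\curve}\gg\lambda,
\end{equation}
and proved in \cite{BR15} that
\begin{equation}\label{BRbound}
N_{F,\curve}\gg\lambda/B_\lambda^{5/2}.
\end{equation}
Here $B_\lambda$ is the largest number of integer points on an arc of size $\sqrt\lambda$ of the circle of radius $\lambda$. One has $B_\lambda\ll\log\lambda$, so \eqref{BRbound} gives $N_{F,\curve}\gg\lambda/(\log\lambda)^{5/2}$. A conjecture of Cilleruelo and Granville \cite{CG} predicts that $B_\lambda$ is bounded, but this is still open.

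We prove \eqref{conj} unconditionally, with no need to bound $B_\lambda$. The result holds on every flat torus and for every $C^2$ curve other than a geodesic.

\begin{theorem}\label{thm main}
Let $\curve$ be a $C^2$ curve in a flat torus $\TT^2$, not contained in a geodesic. There are constants $c,\lambda_0>0$, depending on $\curve$ and $\TT^2$, such that every real eigenfunction with $\lambda\geq\lambda_0$ satisfies
\[
N_{F,\curve}\geq c\lambda .
\]
\end{theorem}

Together with the upper bound of \cite{BR12}, this gives $N_{F,\curve}\asymp\lambda$ for real analytic curves of nowhere vanishing curvature on the standard torus.

We also find how the constant depends on the curve, and allow the curve to shrink with $\lambda$. Call a $C^2$ arc of length $\ell\leq1$ \emph{pinched} if its curvature $\kappa$ satisfies, for some $K>0$,
\begin{equation}\label{pinched}
K\leq\kappa\leq2K,\qquad K\ell\leq\tfrac12 .
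\end{equation}
We call $w=K\ell^2$ the \emph{width} of the arc. It is comparable to the largest distance from the arc to its chord.

\begin{theorem}\label{thm arcs}
There is an absolute constant $c>0$ with the following property. If $\lambda\geq\lambda_0(\TT^2)$, then for every real eigenfunction $F$ and every pinched arc $\curve$ of width $w\geq\lambda^{-1/3000}$,
\[
N_{F,\curve}\geq c\lambda w .
\]
\end{theorem}

A $C^2$ curve whose curvature is not identically zero contains a pinched arc, so Theorem~\ref{thm main} follows from Theorem~\ref{thm arcs}. The zeros that we find come from sign changes of $F$ along $\curve$.

In \S~\ref{sec sharp} we check that the order $\lambda w$ is attained on every pinched arc, and that Theorem~\ref{thm main} fails for geodesics and can fail for broken lines. The exponent $1/3000$ has not been optimized. Our method does not reach widths close to the wavelength $1/\lambda$.

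\subsection{Uniform $L^p$ restriction theorems}
The bound \eqref{BRbound} was deduced in \cite{BR15} from the estimates
\[
\|F\|_{L^4(\curve)}\ll B_\lambda^{1/4}\|F\|_2,\qquad
\|F\|_{L^1(\curve)}\gg B_\lambda^{-1/2}\|F\|_2,
\]
and a uniform lower bound for the $L^1$ norm was conjectured there. We remove $B_\lambda$ from both estimates.

\begin{theorem}\label{thm L4}
Let $\TT^2$ be a flat torus.
\begin{enumerate}
\item Let $\sigma$ be a probability measure on $\TT^2$ whose Fourier coefficients satisfy $|\widehat\sigma(\xi)|\ll|\xi|^{-\beta}$ for some $\beta>0$. Then $\|F\|_{L^4(\sigma)}\ll_\sigma\|F\|_2$ for all eigenfunctions $F$.
\item Let $\curve$ be a $C^2$ curve with nowhere vanishing curvature. Then for $\lambda\geq\lambda_0(\curve,\TT^2)$,
\[
\|F\|_{L^p(\curve)}\asymp_\curve\|F\|_2,\qquad 1\leq p\leq4 .
\]
\end{enumerate}
\end{theorem}

The frequencies of $F^2$ are the sums $\mu+\nu$ of two lattice points on the circle of radius $\lambda$. Thus they are twice the medians (midpoints) of the chords $(\mu,\nu)$. The factor $B_\lambda$ enters \cite{BR15} when one counts chords whose medians are close together.

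Our new step is to sort the chords by the greatest common divisor of their endpoints, viewed as quadratic integers. Chords with a large common divisor and nearby medians have almost coprime common divisors. All of these divide $\lambda^2$, so there is room for only boundedly many. Chords with a small common divisor have well separated directions. Among them, the long ones are controlled by Jarn\'ik's theorem. We do not count the short ones at all: no two of them share an endpoint, and so their contribution to $F^2$ is bounded pointwise.

\subsection{Prior results}
On the standard torus, the case $p=2$ of Theorem~\ref{thm L4}(ii) for smooth curves is due to Bourgain and Rudnick \cite{BR09}. For $L^2$ inequalities with respect to more general measures see Burq, Germain, Sorella and Zhu \cite{BGSZ}. For Lebesgue measure, Theorem~\ref{thm L4}(i) is the theorem of Cooke \cite{Cooke} and Zygmund \cite{Zygmund}, which Xie and Zhang \cite{XZ} have recently extended to all $p<6$. Their results concern exact additive relations between lattice points, whereas restriction to a curve also involves approximate ones. See \cite{ZZ} for a recent account of toral restriction problems and the role of $B_\lambda$.

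As far as we know, \eqref{BRbound} was the best lower bound for $N_{F,\curve}$ valid for all eigenfunctions. The bound \eqref{conj} was known for almost all eigenvalues \cite{BR11,BR15}. Random eigenfunctions were treated by Rudnick and Wigman \cite{RW}; see also \cite{CNNV,Nguyen}.

We take from \cite{BR09,BR15} the grouping of frequencies by Jarn\'ik's theorem, the use of medians, and the passage from an $L^4$ bound to an $L^1$ bound and then to sign changes. The idea of comparing common divisors of lattice points with their differences goes back to Cilleruelo and C\'ordoba \cite{CC}. Here it is applied to medians.

\section{Lattice points and chords}\label{sec lattice}

\subsection{Lattice points on a circle}
We identify $\R^2$ with $\C$. Let $\Lambda=\{\mu:\langle\mu,\Gamma\rangle\subset2\pi\Z\}$ be the dual lattice, and let $\vE=\{\mu\in\Lambda:|\mu|=\lambda\}$. Giving the torus total mass one, we have
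\[
F(x)=\sum_{\mu\in\vE}a_\mu e^{i\langle\mu,x\rangle},\qquad
\|F\|_2^2=\sum_{\mu\in\vE}|a_\mu|^2 .
\]
From now on implied constants are absolute unless a subscript indicates otherwise. We assume that $\lambda$ is large in terms of $\Lambda$, and all $o(1)$ terms are uniform once $\Lambda$ is fixed.

The first two lemmas are standard.

\begin{lemma}\label{lem field}
Either $\#\vE\leq4$ for all $\lambda$, or there is $s\in\C^\times$ such that $s\Lambda$ lies in the ring of integers $\OO$ of an imaginary quadratic field. In both cases $\#\vE\leq\lambda^{o(1)}$.
\end{lemma}

\begin{proof}
Let $\omega_1,\omega_2$ be a basis of $\Lambda$. If $\#\vE>4$ for some $\lambda$, then $\vE$ contains three pairwise non-proportional vectors $p_j\omega_1+q_j\omega_2$. The three equations
\[
p_j^2|\omega_1|^2+2p_jq_j\langle\omega_1,\omega_2\rangle+q_j^2|\omega_2|^2=\lambda^2
\]
form a linear system with determinant $2\prod_{i<j}(p_iq_j-p_jq_i)\neq0$. Hence $|\omega_1|^2$, $\langle\omega_1,\omega_2\rangle$ and $|\omega_2|^2$ are rational multiples of $\lambda^2$. So $\tau=\omega_2/\omega_1$ has rational trace and norm, and generates an imaginary quadratic field. Take $s=q/\omega_1$, where $q$ is a positive integer with $q\tau\in\OO$.

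The number of elements of $\OO$ of norm $n$ is at most six times the number of divisors of $n$. This gives the last assertion.
\end{proof}

\begin{lemma}[Jarn\'ik \cite{Jarnik}]\label{lem Jarnik}
A subset of $\vE$ of diameter at most $\lambda^{0.32}$ has at most two elements.
\end{lemma}

\begin{proof}
Three points of $\vE$ span a triangle whose area is at least half the covolume of $\Lambda$. This area equals the product of the sides divided by $4\lambda$. If all sides were at most $\lambda^{0.32}$, it would be less than $\lambda^{-0.04}$.
\end{proof}

\subsection{Chords with nearby medians}
A \emph{chord} is an ordered pair $(\mu,\nu)\in\vE\times\vE$, where $\mu=\nu$ is allowed. In place of its median we use the sum $z=\mu+\nu$. Throughout the paper
\[
\rho=\lambda^{1/300}.
\]
The following proposition is the main arithmetic input.

\begin{proposition}\label{prop chords}
Let $\vA\subset\vE$ lie in an arc of angle $\pi/2$. There is a set $\vX\subset\vA\times\vA$ of exceptional chords such that:
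\begin{enumerate}
\item each point of $\vA$ is the first entry of at most one chord in $\vX$, and the second entry of at most one;
\item any set of diameter at most $10\rho$ contains the sums of at most $66$ chords in $(\vA\times\vA)\setminus\vX$.
\end{enumerate}
\end{proposition}

If $\#\vE\leq4$ we take $\vX=\emptyset$. Otherwise we replace $\Lambda$ by the lattice $s\Lambda$ of Lemma~\ref{lem field}, which multiplies all lengths by the constant $|s|$. So for the rest of this section we assume that $\Lambda\subset\OO$, and it suffices to prove (ii) for sets of diameter at most
\[
R=\lambda^{1/250}.
\]
All chords below lie in $\vA\times\vA$, so their sums satisfy $|z|\geq\lambda$.

\subsection{The height of a chord}
To a chord $(\mu,\nu)$ we attach an ideal and a complex number of modulus one:
\[
\fg=\mu\OO+\nu\OO,\qquad u=\mu\nu/\lambda^2 .
\]
The \emph{height} of the chord is the norm $\Nm\fg$. (For $\Lambda=\Z^2$ it is $|\gcd(\mu,\nu)|^2$, with the gcd taken in $\Z[i]$.) A chord is \emph{high} if $\Nm\fg>\lambda^{1/4}$, and \emph{low} otherwise.

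Since $u\bar\mu=\nu$ and $u\bar\nu=\mu$, we have
\begin{equation}\label{reflection}
u=z/\bar z,\qquad u\bar\fg=\fg .
\end{equation}
In particular $z$ determines both $\mu+\nu$ and $\mu\nu=\lambda^2z/\bar z$. So at most two chords have a given sum.

\begin{lemma}\label{lem high}
A set of diameter at most $R$ contains the sums of at most $62$ high chords.
\end{lemma}

\begin{proof}
Otherwise it contains distinct sums $z_1,\dots,z_{32}$ of high chords, with ideals $\fg_1,\dots,\fg_{32}$. The integer $\lambda^2=\mu\bar\mu$ belongs to every $\fg_j$. Also $z_j\in\fg_j$, so for $i\neq j$ the ideal $\fg_i+\fg_j$ contains $z_i-z_j\neq0$. Therefore
\[
\Nm(\fg_i+\fg_j)\leq|z_i-z_j|^2\leq R^2 .
\]
Non-negative integers $e_j$ satisfy $\sum_je_j\leq\max_je_j+\sum_{i<j}\min(e_i,e_j)$. Applying this to the exponents of each prime ideal in the $\fg_j$, we see that
\[
\prod_j\fg_j\quad\text{divides}\quad\lambda^2\prod_{i<j}(\fg_i+\fg_j).
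\]
Taking norms gives $\lambda^8<\lambda^4R^{32\cdot31}=\lambda^{4+992/250}$, which is false.
\end{proof}

\begin{lemma}\label{lem low}
For two low chords, either $u=u'$ or $|u-u'|\geq\lambda^{-1/4}$.
\end{lemma}

\begin{proof}
By \eqref{reflection},
\[
(u-u')\,\bar\fg\,\bar\fg'\subset\fg\,\bar\fg'+\bar\fg\,\fg'\subset\OO .
\]
If $u\neq u'$, the left side is a nonzero integral ideal. Its norm $|u-u'|^2\Nm\fg\,\Nm\fg'$ is then at least $1$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop chords}}
Let $\vX$ be the set of low chords with $|\mu-\nu|\leq\lambda^{0.7}$. If $(\mu,\nu)$ and $(\mu,\nu')$ both lie in $\vX$, then
\[
|u-u'|=|\nu-\nu'|/\lambda\leq2\lambda^{-0.3}<\lambda^{-1/4}.
\]
By Lemma~\ref{lem low} we get $u=u'$, that is, $\nu=\nu'$. Since $\vX$ is symmetric under exchanging the two entries, this proves (i).

For (ii), fix a set of diameter at most $R$. By Lemma~\ref{lem high}, it is enough to show that it contains the sums of at most four low chords with $|\mu-\nu|>\lambda^{0.7}$. Any two such chords satisfy
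\[
|u-u'|=\Big|\frac z{\bar z}-\frac{z'}{\bar z'}\Big|\leq\frac{2|z-z'|}{|z|}\leq\frac{2R}\lambda<\lambda^{-1/4},
\]
so they all have the same $u$. Fix $v$ with $v^2=u$. Since $\nu=u\bar\mu$, each of these chords has the form
\[
\mu=(x+iy)v,\qquad\nu=(x-iy)v,\qquad x^2+y^2=\lambda^2,\qquad2|y|>\lambda^{0.7},
\]
with $x,y$ real and $z=2xv$. Take two of them for which $y$ and $y'$ have the same sign. Then $|x-x'|\leq R/2$, and
\[
|y-y'|=\frac{|x^2-x'^2|}{|y+y'|}\leq\frac{\lambda R}{\lambda^{0.7}}=\lambda^{0.304}.
\]
Hence $|\mu-\mu'|\leq\lambda^{0.32}$. By Lemma~\ref{lem Jarnik} there are at most two choices of $\mu$ for each sign of $y$, and $\mu$ determines $\nu$. \qed

\section{Integrals along a pinched arc}\label{sec arc}

\subsection{Phase functions}
Let $\gamma:[0,\ell]\to\R^2$ be a unit speed parameterization of a lift of a pinched arc. For $\xi\neq0$ put $\phi_\xi(t)=\langle\xi,\gamma(t)\rangle$. Then
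\[
\phi_\xi'(t)=|\xi|\sin\alpha(t),
\]
where $\alpha$ is a monotone $C^1$ function with $K\leq|\alpha'|\leq2K$. By \eqref{pinched}, the range of $\alpha$ has length at most $1$. So $\phi_\xi'$ and $\phi_\xi''$ each vanish at most once. From $|\sin\alpha|\geq\frac2\pi\dist(\alpha,\pi\Z)$ we obtain
\begin{equation}\label{sublevel}
\meas\{t:|\phi_\xi'(t)|\leq y\}\leq\frac{\pi y}{K|\xi|},\qquad y>0 .
\end{equation}

\subsection{An oscillatory integral}
We need van der Corput's estimate, as in \cite[\S 3]{BR15}. We recall the proof to show that two derivatives suffice.

\begin{lemma}\label{lem vdC}
For any interval $J\subset[0,\ell]$ and any $g\in C^1(J)$,
\[
\frac1\ell\Big|\int_Jg(t)e^{i\phi_\xi(t)}dt\Big|\ll(w|\xi|)^{-1/2}\Big(\sup_J|g|+\int_J|g'|\Big).
\]
\end{lemma}

\begin{proof}
First let $g=1$, and put $y=(K|\xi|)^{1/2}$. By \eqref{sublevel}, the set where $|\phi_\xi'|\leq y$ contributes $O(1/y)$ to the integral. The rest of $J$ consists of at most four intervals on which $\phi_\xi'$ is monotone and $|\phi_\xi'|>y$. Integration by parts shows that each of them also contributes $O(1/y)$. Now $1/y=\ell(w|\xi|)^{-1/2}$. As this bound holds for all subintervals, the case of general $g$ follows by one more integration by parts.
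\end{proof}

\subsection{Sums of two exponentials}
Two close frequencies can almost cancel on a short arc. The next lemma shows that their sum is nevertheless evenly spread along the arc.

\begin{lemma}\label{lem two}
Let $a,b\in\C$ and $A(t)=a+be^{i\phi_\xi(t)}$. Then
\[
\frac1\ell\int_0^\ell|A|^2dt\gg\max_{[0,\ell]}|A|^2\gg\min(1,w|\xi|)^2\big(|a|^2+|b|^2\big).
\]
\end{lemma}

\begin{proof}
Let $V=\max|\phi_\xi'|$. Taking $y=V$ in \eqref{sublevel} gives $V\ell\geq w|\xi|/\pi$. It follows that $|\phi_\xi''|\leq2K|\xi|\leq2\pi V/\ell$. So there is an interval $J\subset[0,\ell]$ of length $\ell/4\pi$ on which $|\phi_\xi'|\geq V/2$. Its image $Y=\phi_\xi(J)$ is an interval of length $2r\asymp V\ell$.

Let $m$ be the mean of $e^{iy}$ over $Y$. Then $|m|=|\sin r|/r$, so $1-|m|^2\asymp\min(1,V\ell)^2$. Changing variables,
\begin{equation}\label{two lower}
\frac1\ell\int_0^\ell|A|^2dt\geq\frac1{V\ell}\int_Y|a+be^{iy}|^2dy\gg|a+bm|^2+|b|^2\min(1,V\ell)^2 .
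\end{equation}
The range of $\phi_\xi$ contains $Y$ and has length at most $V\ell$. Therefore
\[
|A(t)|\leq|a+bm|+|b|\min(2,V\ell)
\]
for all $t$, which gives the first inequality. The second follows from \eqref{two lower}, since $|a|\leq|a+bm|+|b|$ and $V\ell\gg w|\xi|$.
\end{proof}

\section{A square function inequality}\label{sec square}

By Lemma~\ref{lem Jarnik}, each point of $\vE$ has at most one other point of $\vE$ within distance $\rho$. So $\vE$ splits into \emph{clusters} of one or two points, such that each cluster has diameter at most $\rho$ and points of different clusters are more than $\rho$ apart. Let $\vE^*$ contain one point from each cluster. For $\mu\in\vE^*$, let $F_\mu$ be the part of $F$ with frequencies in the cluster of $\mu$. Put
\[
S=\Big(\sum_{\mu\in\vE^*}|F_\mu|^2\Big)^{1/2},\qquad D=\sum_{\mu\in\vE}|a_\mu| .
\]
By Cauchy--Schwarz and Lemma~\ref{lem field},
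\begin{equation}\label{S and D}
S^2\leq2\|F\|_2^2,\qquad D\leq\lambda^{o(1)}\|F\|_2 .
\end{equation}

\begin{proposition}\label{prop square}
Let $\sigma$ be a probability measure on $\TT^2$, and let $\eta$ be the supremum of $|\widehat\sigma(\xi)|$ over $\xi\in\Lambda$ with $|\xi|>\rho$. Then
\begin{align}
\int|F|^2d\sigma&=\int S^2d\sigma+O(\eta D^2),\label{second moment}\\
\int|F|^4d\sigma&\ll\int S^4d\sigma+\eta D^4.\label{fourth moment}
\end{align}
\end{proposition}

\begin{proof}
The function $|F|^2-S^2$ is the sum of the terms $a_\mu\bar a_\nu e^{i\langle\mu-\nu,x\rangle}$ with $\mu,\nu$ in different clusters. This gives \eqref{second moment}.

For \eqref{fourth moment}, divide $\vE^*$ into four sets, each lying in a quadrant. By the triangle inequality it suffices to treat $G=\sum_{\mu\in\vA}F_\mu$, where $\vA$ is one of these sets. With $\vX$ as in Proposition~\ref{prop chords}, write $G^2=G_0+G_1$, where
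\[
G_0=\sum_{(\mu,\nu)\in\vX}F_\mu F_\nu,\qquad
G_1=\sum_{(\mu,\nu)\in(\vA\times\vA)\setminus\vX}F_\mu F_\nu .
\]
By Proposition~\ref{prop chords}(i), at every point of the torus
\[
|G_0|\leq\frac12\sum_{(\mu,\nu)\in\vX}\big(|F_\mu|^2+|F_\nu|^2\big)\leq S^2 .
\]

Next expand $|G_1|^2$ as a sum of terms $F_\mu F_\nu\overline{F_{\mu'}F_{\nu'}}$. Call the chords $(\mu,\nu)$ and $(\mu',\nu')$ close if $|\mu+\nu-\mu'-\nu'|\leq5\rho$. By Proposition~\ref{prop chords}(ii), each chord occurring in $G_1$ is close to at most $66$ such chords. Using $|ab|\leq\frac12(|a|^2+|b|^2)$, we bound the total of the close terms pointwise by
\[
66\sum_{\mu,\nu\in\vA}|F_\mu F_\nu|^2\leq66S^4 .
\]
In each remaining term, every frequency lies within $4\rho$ of $\mu+\nu-\mu'-\nu'$, and so has length greater than $\rho$. These terms contribute at most $\eta D^4$ to the integral. Since $|G|^4\leq2|G_0|^2+2|G_1|^2$, this proves \eqref{fourth moment}.
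\end{proof}

\section{Restriction estimates: Proof of Theorem~\ref{thm L4}}\label{sec restriction}

\subsection{Upper bounds}
For $\sigma$ as in part (i) we have $\eta\ll_\sigma\lambda^{-\beta/300}$. So \eqref{S and D} and \eqref{fourth moment} prove part (i) for large $\lambda$. For bounded $\lambda$ it follows from $\|F\|_\infty\leq(\#\vE)^{1/2}\|F\|_2$.

A $C^2$ curve with nowhere vanishing curvature is a finite union of pinched arcs. By Lemma~\ref{lem vdC}, its normalized arc length measure satisfies the hypothesis of (i) with $\beta=1/2$. This gives the upper bound in part (ii).

\subsection{Lower bounds}
Let $\gamma$ be a pinched arc of width $w\geq\lambda^{-1/3000}$. Set $f=F\circ\gamma$, and for $\mu\in\vE^*$ set $f_\mu=F_\mu\circ\gamma$. We measure the size of $F$ on the arc by
\[
M=\Big(\sum_{\mu\in\vE^*}M_\mu^2\Big)^{1/2},\qquad M_\mu=\max_{[0,\ell]}|f_\mu| .
\]
If the cluster of $\mu$ is $\{\mu,\nu\}$, then $|f_\mu|=|a_\mu+a_\nu e^{i\phi_{\nu-\mu}}|$ with $|\nu-\mu|\gg_\Lambda1$. If it is $\{\mu\}$, then $|f_\mu|=|a_\mu|$. Since $w\leq1$, Lemma~\ref{lem two} gives
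\begin{equation}\label{M lower}
\frac1\ell\int_0^\ell S(\gamma(t))^2dt\gg M^2,\qquad M\gg_\Lambda w\|F\|_2 .
\end{equation}
By \eqref{S and D} we then have $M\leq D\leq\lambda^{o(1)}M/w$. Hence for $1\leq k\leq4$,
\begin{equation}\label{errors}
(w\rho)^{-1/2}\Big(\frac DM\Big)^k\leq\lambda^{o(1)}w^{-9/2}\rho^{-1/2}\leq\lambda^{-1/6000+o(1)}=o(1).
\end{equation}

\begin{proposition}\label{prop L1}
There is an absolute constant $c_1\in(0,1)$ such that, on every pinched arc of width $w\geq\lambda^{-1/3000}$,
\[
\frac1\ell\int_0^\ell|f|\,dt\geq c_1M,\qquad\frac1\ell\int_0^\ell|f|^2dt\leq4M^2 .
\]
\end{proposition}

\begin{proof}
Let $\sigma$ be the normalized arc length measure on the arc. Lemma~\ref{lem vdC} gives $\eta\ll(w\rho)^{-1/2}$, and $S\leq M$ on the arc. By Proposition~\ref{prop square}, \eqref{M lower} and \eqref{errors},
\[
M^2\ll\int|F|^2d\sigma\leq(1+o(1))M^2,\qquad\int|F|^4d\sigma\ll M^4 .
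\]
H\"older's inequality now gives
\[
\|F\|_{L^1(\sigma)}\geq\|F\|_{L^2(\sigma)}^3\big/\|F\|_{L^4(\sigma)}^2\gg M .\qedhere
\]
\end{proof}

Apply this to one fixed pinched arc of $\curve$. By \eqref{M lower}, we get $\|F\|_{L^1(\curve)}\gg_{\curve}\|F\|_2$ for large $\lambda$. This completes the proof of Theorem~\ref{thm L4}.

\section{Counting sign changes: Proof of Theorem~\ref{thm arcs}}\label{sec zeros}

\subsection{Overview}
We keep the notation of \S~\ref{sec restriction}, with $F$ real. As in \cite[\S 5]{BR15}, we detect a sign change on a short interval by comparing the integral of $|f|$ with the integral of $f$. We do this with a moving average, which needs only two derivatives of $\gamma$. Set
\[
C_1=\frac{64\pi}{c_1^2},\qquad T=\frac{C_1}{\lambda K\ell}=\frac{C_1\ell}{\lambda w},
\]
so that $T=o(\ell)$. For $t\in I=[0,\ell-T]$ define
\[
\tilde f(t)=\frac1T\int_0^Tf(t+s)\,ds,\qquad h(t)=\frac1T\int_0^T|f(t+s)|\,ds .
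\]
We will show that
\begin{equation}\label{average small}
\frac1\ell\int_I|\tilde f|^2dt\leq\Big(\frac{4\pi}{C_1}+o(1)\Big)M^2 .
\end{equation}

Granting this, let $U$ be the set of $t\in I$ such that $f$ takes both signs on $[t,t+T]$. Outside $U$ we have $h=|\tilde f|$. By Fubini's theorem and Cauchy--Schwarz,
\[
\int_Ih\geq\int_T^{\ell-T}|f|,\qquad\int_Ih^2\leq\int_0^\ell|f|^2 .
\]
Using Cauchy--Schwarz on $U$ and on the two end intervals, we obtain
\[
\int_0^\ell|f|\leq\int_I|\tilde f|+\Big((\meas U)^{1/2}+(2T)^{1/2}\Big)\Big(\int_0^\ell|f|^2\Big)^{1/2}.
\]
Insert Proposition~\ref{prop L1} and \eqref{average small}, and divide by $\ell M$. This gives
\[
c_1\leq\frac{c_1}4+2\Big(\frac{\meas U}\ell\Big)^{1/2}+o(1),
\]
so $\meas U\geq c_1^2\ell/16$ for large $\lambda$.

Choose a largest set of points $t_1,\dots,t_n\in U$ at mutual distances greater than $T$. The intervals $[t_j-T,t_j+T]$ cover $U$, so $2Tn\geq\meas U$. The intervals $[t_j,t_j+T]$ are disjoint, and $f$ changes sign on each of them. Therefore
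\[
N_{F,\curve}\geq n\geq\frac{c_1^2\ell}{32T}=\frac{c_1^2}{32C_1}\,\lambda w .
\]
This proves Theorem~\ref{thm arcs}, and with it Theorem~\ref{thm main}.

\subsection{Proof of \eqref{average small}}
For $\mu\in\vE^*$ put
\[
g_\mu(t)=\frac1T\int_0^Te^{is\phi_\mu'(t)}ds .
\]
Let $\nu$ lie in the cluster of $\mu$, and let $t\in I$ and $0\leq s\leq T$. Taylor's formula and $\ell\leq1$ give
\[
|\phi_\nu(t+s)-\phi_\nu(t)-s\phi_\mu'(t)|\leq\rho T+\lambda KT^2\leq\frac{C_1\rho+C_1^2}{\lambda w}\leq\lambda^{-1/2}.
\]
Since $\lambda^{-1/2}D=o(M)$, we have uniformly on $I$
\begin{equation}\label{expansion}
\tilde f=\sum_{\mu\in\vE^*}g_\mu f_\mu+o(M).
\end{equation}

We have $|g_\mu|\leq1$ and $|g_\mu'|\leq\lambda KT=C_1/\ell$. So for any $\mu,\mu'\in\vE^*$, the function $g_\mu\overline{g_{\mu'}}$ is bounded by $1$ and has total variation at most $2C_1$. Expand the square of the sum in \eqref{expansion}, and apply Lemma~\ref{lem vdC} to each pair of frequencies from different clusters. This yields
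\[
\frac1\ell\int_I\Big|\sum_{\mu\in\vE^*}g_\mu f_\mu\Big|^2dt
\leq\sum_{\mu\in\vE^*}\frac{M_\mu^2}\ell\int_I|g_\mu|^2dt+O\big(C_1(w\rho)^{-1/2}D^2\big).
\]
The error term is $o(M^2)$ by \eqref{errors}.

Finally $|g_\mu|\leq2/(T|\phi_\mu'|)$, so \eqref{sublevel} gives
\[
\meas\{t:|g_\mu(t)|>y\}\leq\frac{2\pi}{\lambda KTy}=\frac{2\pi\ell}{C_1y}.
\]
Hence
\[
\frac1\ell\int_I|g_\mu|^2dt\leq\int_0^12y\cdot\frac{2\pi}{C_1y}\,dy=\frac{4\pi}{C_1}.
\]
Together with \eqref{expansion}, this proves \eqref{average small}. \qed

\section{Sharpness and exceptions}\label{sec sharp}

\subsection{Plane waves}
The normals of a pinched arc fill an interval of directions. So there are arbitrarily long vectors $\mu\in\Lambda$ that are normal to the arc at some point. For such $\mu$, with $\lambda=|\mu|$, we have $|\phi_\mu'|\leq2\lambda K\ell$ on the whole arc, and $\phi_\mu$ has at most two intervals of strict monotonicity. The eigenfunction $F=\cos\langle\mu,x\rangle$ therefore satisfies
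\[
N_{F,\curve}\leq\frac2\pi\lambda w+2 .
\]
Combining this with Theorem~\ref{thm arcs}, we find that on every pinched arc of every flat torus
\[
\liminf_{\lambda\to\infty}\ \min_F\frac{N_{F,\curve}}\lambda\asymp w,
\]
with absolute implied constants. Here $\lambda^2$ runs over the eigenvalues, and $F$ over the corresponding real eigenfunctions.

\subsection{Geodesics}
The following example is from \cite[\S 8]{BR15}. Let $\curve=\{x_0+tv:0\leq t\leq L\}$. By Minkowski's theorem, the strip $|\langle\mu,v\rangle|\leq1/L$ contains infinitely many $\mu\in\Lambda$. For each of them, $\cos\langle\mu,x-x_0\rangle$ is positive on $\curve$. Thus a $C^2$ curve satisfies \eqref{conj} if and only if it is not contained in a geodesic.

\subsection{Broken lines}
In Theorem~\ref{thm main}, one cannot replace $C^2$ by piecewise $C^2$. Let $\Lambda$ be the hexagonal lattice, with a basis $\mu_1,\mu_2$ such that $|\mu_1|=|\mu_2|=|\mu_1+\mu_2|$. For odd $k$ consider the eigenfunction
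\[
F=\cos k\langle\mu_1,x\rangle+\cos k\langle\mu_2,x\rangle+\cos k\langle\mu_1+\mu_2,x\rangle .
\]
On the line $\langle\mu_1,x\rangle=\pi$ the last two terms cancel, so $F=-1$ there. The same holds on the line $\langle\mu_2,x\rangle=\pi$. A broken line made of a segment of each is not contained in a geodesic, yet it misses the nodal sets of all these eigenfunctions.

\end{document}
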